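# Global classical solutions of the supercooled Stefan problem via branching targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the supercooled Stefan problem in dimension $d\ge2$. For every smooth bounded domain, and every initial supercooling that is below the latent heat and nondegenerate at the boundary, we construct global-time solutions that are classical inside the domain. At every positive time the interface is smooth and obeys the Stefan law, with no nucleation and no jumps. For such data only weak solutions were previously known. Our solutions are highly non-unique: they approximate prescribed fronts that move faster than the Stefan law allows. The proof prescribes the set that eventually freezes, as a family of thin fingers refined towards the boundary, and shows that the associated parabolic obstacle problem has no singular points.

## 1. Introduction

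A liquid cooled below its freezing point solidifies along a front, and the latent heat released there warms what remains. If $\eta\ge0$ is the amount of supercooling and $h$ is the enthalpy, the one-phase model reads
$$
\partial_th-\Delta\eta=0,\qquad h=\eta-\chi_{\{\eta>0\}}.\tag{$St_1$}
$$
The data are the initial liquid domain $E$ and the initial supercooling $\mu$. Where the interface $\Gamma=\partial\{\eta>0\}$ is smooth, $(St_1)$ says that $\eta$ is caloric in the liquid, that it vanishes on $\Gamma$, and that $\Gamma$ advances into the liquid with speed $|\nabla\eta|$.

In one dimension, blow-up, uniqueness and regularity have been studied in depth [23, 9, 20]. For $d\ge2$ the problem is ill-posed. Fronts are unstable at short wavelengths [19], and they can detach from $\partial E$ only for specially prepared data (see [10] and Proposition 6.2).

Recent progress has come from a particle description. Kim and Kim [14], and Chu, Kim, Kim and Nam [7] for the diffusions $(-\Delta)^s$, view $\eta$ as the density of particles that have not yet hit a space-time barrier. The barrier is determined by the final distribution of stopped particles, called the target, through an obstacle problem for $w=\int_t^\infty\eta$. In those works the initial domain is an output of the construction. For $s=1$ and $\mu<1$, Choi, Kim and Kim [6] then obtained global weak solutions with a prescribed initial domain.

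Weak solutions can be far from the picture of an advancing front. Chu, Kim and Munoz [8] showed that they may nucleate and freeze along fractal sets. Engelstein, Kim and Munoz [11] proved partial regularity in the interior of the region that freezes: the freezing time is $C^1$, and for $\eta<1$ the singular set has parabolic dimension at most $d-1$. To our knowledge, it has been open whether general data admit any solution free of singularities, or even free of nucleation, on any time interval.

We show that such solutions exist for all time.

### 1.1. Summary of main ideas and results

**Assumption 1.** Let $d\ge2$, and let $E\subset\mathbb R^d$ be bounded, open and connected, with $C^\infty$ boundary. The measurable function $\mu$ vanishes outside $E$, satisfies $0\le\mu\le\bar\mu<1$, and is of one of the following types:

- **(A)** $\mu$ is bounded below by a positive constant in $E$ near $\partial E$;
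- **(B)** $\mu\in C^2(\overline E)$, with $\mu=0$ and $\nabla\mu\ne0$ on $\partial E$.

Type (A) includes a uniformly supercooled liquid. Type (B) is the usual class of compatible data.

**Definition 1.1.** A *global classical solution* with data $(\mu,E)$ is a bounded continuous function $\eta\ge0$ on $(0,\infty)\times\mathbb R^d$ with the following properties.

1. $(St_1)$ holds in distributions on $(0,\infty)\times\mathbb R^d$, and $h(t)\to\mu-\chi_E$ in $L^1$ as $t\to0$.
2. $\{\eta>0\}=\{x\in E,\ t<\tau(x)\}$ for a continuous *freezing time* $\tau:E\to(0,\infty]$.
3. On $\{\tau<\infty\}$, $\tau$ is $C^\infty$ and has no critical points. The function $\eta$ is $C^\infty$ up to the graph of $\tau$, where $|\nabla\eta|\,|\nabla\tau|=1$.

**Theorem 1.2** (Global classical solutions: Theorems 3.3, 5.5 and 6.1). *Under Assumption 1 there are infinitely many global classical solutions with data $(\mu,E)$. For each of them and for every $t>0$:*

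*(a) the interface in $E$ at time $t$ is a smooth hypersurface moving with finite positive speed $|\nabla\eta|$;*

*(b) every component of the ice $\{\eta(t,\cdot)=0\}$ meets the initial ice $\mathbb R^d\setminus E$.*

No analyticity, symmetry, smallness or topological hypothesis is needed. The threshold $1$ cannot be raised: if $\mu$ is a constant larger than $1$, conservation of $\int h$ is incompatible with the decay of $\eta$.

Our interfaces accumulate on $\partial E$, because thin channels of liquid reach down to it. Some such behavior is unavoidable. If $\mu$ is constant and $\partial E$ is nowhere analytic, then in every weak solution the closure of the liquid contains $\partial E$ at all times (Proposition 6.2).

The second result describes the non-uniqueness. Move a front through $E$ in a prescribed way (Definition 3.1), and let $\bar\eta$ solve the heat equation ahead of it. Let $\bar\nu$ be $|\nabla\bar\eta|$ divided by the speed of the front. The Stefan law is $\bar\nu=1$. We call the front *fast* if $\sup\bar\nu<1$.

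**Theorem 1.3** (Approximation of fast fronts: Theorem 6.1). *Under Assumption 1, for every fast front there are global classical solutions $\eta_k$, all with data exactly $(\mu,E)$, such that $\eta_k\rightharpoonup\bar\eta$ and $\chi_{\{\tau_k<\infty\}}\rightharpoonup\bar\nu$ weakly-$*$ in $L^\infty$.*

We start from an observation in [14, 7, 6], which goes back in PDE form to [10]. Suppose that $F\subset E$ and that
$$
\Delta u=\chi_F-\mu\ \text{ in }\mathbb R^d,\qquad u>0\text{ in }E,\qquad u=0\text{ outside }E.\tag{1.1}
$$
Then the obstacle problem with weight $\chi_F$ and initial value $u$, which is well-posed, produces a weak solution in which $F$ freezes. We choose $F$ so that this obstacle problem has no singular points. There are three steps.

- *A fast front exists (Section 3).* We collapse $E$ rapidly towards a lower-dimensional spine. During a self-similar collapse the supercooling decays like a small power of the thickness, so the front can eventually be stopped without a change of topology.
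- *The density $\bar\nu$ is replaced by fingers (Section 4).* They are orthogonal to the front and are refined towards $\partial E$. A finger may end abruptly but may only widen slowly. A fixed point argument adjusts the widths so that the overdetermined condition (1.1) holds exactly.
- *There are no singular points (Section 5).* We follow a hypothetical singular point through all scales. At the scale of the fingers the limiting solution is monotone along them, and this excludes a singularity.

Replacing an unstable interface by a mixing zone is an idea from the Muskat problem [21, 24, 5]. There the resulting solutions are weak, whereas here the interface stays smooth. The shape of $F$ is inspired by viscous fingers [22] and by domain branching [16]. We treat only the local diffusion $s=1$.

## 2. Preliminaries

We write
$$
\mathcal H=\partial_t-\Delta,\qquad L(x)=\operatorname{dist}(x,\partial E),\qquad p_e(x)=\tfrac12(x\cdot e)_+^2\quad(|e|=1).
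$$
For $z=(t,x)$ let $Q_r(z)=[t-r^2,t]\times\overline{B_r(x)}$, and let $Q_r=Q_r(0)$. The notation $a\simeq b$ means $cb\le a\le Cb$. Linear parabolic estimates are used as in [17].

### 2.1. The weighted obstacle problem

Let $f:\mathbb R^d\to[0,1]$ be measurable. A *solution with weight $f$* is a function $w\ge0$, locally in $W^{2,1}_q$ for all $q<\infty$, such that
$$
\mathcal Hw=-f\chi_{\{w>0\}}.
$$
The Cauchy and Cauchy–Dirichlet problems with bounded continuous nonnegative data have unique bounded solutions [13].

Solutions are stable under locally uniform convergence of $w$ together with weak-$*$ convergence of $f$. Indeed, the equation passes to the limit on $\{w>0\}$, and $\mathcal Hw=0$ a.e. on $\{w=0\}$.

If $z=(t,x)\in\overline{\{w>0\}}$ and $f=1$ near $\overline{B_r(x)}$, the standard nondegeneracy estimate [4] gives
$$
\sup_{Q_r(z)}w\ge c_dr^2.\tag{2.1}
$$

**Lemma 2.1** (Comparison). *Let $w_i$ be a solution with weight $f_i$, $i=1,2$.*

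*(a) If $f_1\ge f_2$, then $(w_1-w_2)_+$ is subcaloric.*

*(b) If $\psi=\psi(x)$ satisfies $\Delta\psi=f_1-f_2$, then $|w_1-w_2-\psi|$ is subcaloric where it exceeds $|\psi|$.*

*Proof.* Where $w_1>0$ we have $\mathcal H(w_1-w_2)\le f_2-f_1$. This gives (a). For (b), the inequality $w_1-w_2-\psi>|\psi|$ forces $w_1>0$, and hence $\mathcal H(w_1-w_2-\psi)\le0$. The other sign is symmetric. ∎

### 2.2. Regular and singular points

Suppose that $f=1$ near a point of $\partial\{w>0\}$. The point is *regular* if, after a rotation, $\{w>0\}$ is locally $\{x_d>g(t,x')\}$ with $g\in C^\infty$, and $w$ is $C^\infty$ up to this graph. Otherwise it is *singular*. We use two known results.

**Proposition 2.2** (Flatness implies smoothness [2, 4, 15]). *There are $\varepsilon_*,C>0$, depending only on $d$, such that the following holds. Let $v$ be a solution with weight $1$ in $Q_1$, with $|v-p_e|\le\varepsilon\le\varepsilon_*$.*

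*(a) If $v$ is also a solution in a full neighborhood of $0$, and $0\in\partial\{v>0\}$, then $0$ is regular.*

*(b) There are a unit vector $e'$ and a number $|a|\le C\sqrt\varepsilon$ such that*
$$
\left|v-\tfrac12(x\cdot e'-a)_+^2\right|\le C(\beta+|a|)^3\quad\text{in }Q_\beta,\qquad0<\beta\le1.
$$

Part (b) is the Taylor expansion at the nearest free boundary point $(0,ae')$.

**Proposition 2.3** (Stationary blow-ups [3, 12]). *Let $v$ be a time-independent solution with weight $1$ near $0\in\partial\{v>0\}$. Then $v\in C^{1,1}$. Moreover $r^{-2}v(r\,\cdot)$ converges in $C^1_{\rm loc}$, either to some $p_e$, or to a quadratic form $p\ge0$ with $\Delta p=1$. If $p$ has rank one, then $|v-p|\le C|x|^{2+\alpha_0}$ for some $\alpha_0>0$.*

## 3. Fast fronts

### 3.1. Fronts and their potentials

**Definition 3.1.** A *front* consists of the following.

- A compact set $G\subset E$, which is the closure of a smooth connected domain. We put $Z=E\setminus G$, and denote the first Dirichlet eigenvalue of the interior of $G$ by $\lambda$.
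- A smooth function $\sigma:\overline Z\to[0,1]$ without critical points, equal to $0$ on $\partial E$ and to $1$ on $\partial G$. We put $n=\nabla\sigma/|\nabla\sigma|$.
- An arrival time $T=\Theta(\sigma)$ on $Z$, where $\Theta:(0,1)\to(0,\infty)$ is a smooth increasing diffeomorphism. We put $T=\infty$ on $G$.

Near $0$ we require $\Theta=c\sigma^2$ for Type (A) and $\Theta=c\sigma$ for Type (B). Near $1$ we require $\Theta=c'-\lambda^{-1}\log(1-\sigma)$.

Let $\bar\eta$ be the bounded caloric function in $\{x\in E,\ 0<t<T(x)\}$ with initial value $\mu$ and zero lateral values. Extended by zero, it is subcaloric. Define
$$
\bar\nu(x)=|\nabla\bar\eta(T(x),x)|\,|\nabla T(x)|\ \text{ on }Z,\qquad W(t,x)=\int_t^\infty\bar\eta(s,x)\,ds,\qquad U=W(0,\cdot),
$$
and set $\bar\nu=0$ outside $Z$. The front is *fast* if $\sup\bar\nu<1$.

**Lemma 3.2.** *Every front has the following properties.*

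*(a) $\bar\nu\simeq1$ on $Z$. For some $\alpha\in(0,\frac12]$,*
$$
|\bar\nu(x)-\bar\nu(x')|\le C\big(|x-x'|/L(x)\big)^\alpha\qquad(x,x'\in Z).\tag{3.1}
$$

*(b) $\mathcal HW=-\bar\nu\chi_{\{W>0\}}$, and $\Delta U=\bar\nu-\mu$ in $\mathbb R^d$. Also $W>0$ on $[0,\infty)\times G$, and $W(t)\to0$ uniformly as $t\to\infty$.*

*(c) Let $D(t,x)=(T(x)-t)/|\nabla T(x)|$. Uniformly for $x\in Z$ outside any fixed neighborhood of $G$,*
$$
W=\tfrac12\bar\nu\,D_+^2\,(1+o(1))\qquad\text{as }D_+/L\to0.\tag{3.2}
$$
*In particular $U\ge cL^2$ in $E$.*

*Proof.* (a) On compact subsets of $Z$ this follows from Schauder estimates and Hopf's lemma.

Consider next a neighborhood of $\partial E$. For Type (B), $\nabla\bar\eta$ is Hölder continuous up to $t=0$, and it does not vanish on $\partial E$. This gives (a).

For Type (A), rescale parabolically by $L=L(x)$ around $(T(x),x)$. Since $T\simeq L^2$, the rescaled fronts are uniformly smooth on a cylinder of fixed size that avoids the initial time. Schauder estimates give the upper bound and (3.1). A ball of radius $cL$, tangent to the front at $x$, lies in the liquid for all $t<T(x)$, and $\mu\ge c$ on it. Comparison with the Dirichlet solution in this ball gives $|\nabla\bar\eta(T(x),x)|\ge c/L$. Since $|\nabla T|\simeq L$, this is the lower bound.

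Finally consider a neighborhood of $G$. If $\sigma(t)$ is the level of the front at time $t$, the first eigenvalue of the liquid is at least $\lambda-C(1-\sigma(t))$. Hence
$$
\frac d{dt}\|\bar\eta\|_{L^2}\le-\big(\lambda-C(1-\sigma(t))\big)\|\bar\eta\|_{L^2}.\tag{3.3}
$$
For large $t$ we have $1-\sigma(t)=ce^{-\lambda t}$. So $v=e^{\lambda t}\bar\eta$ is bounded in $L^2$, and then in every $C^k$ up to the front.

Map the liquid onto the interior of $G$ by diffeomorphisms that are $O(e^{-\lambda t})$-close to the identity. In these coordinates $\partial_tv=(\Delta+\lambda)v+O(e^{-\lambda t})$. By Duhamel's formula, the spectral gap and interpolation, $v$ converges exponentially in $C^2$ to a multiple of the first eigenfunction. The multiple is positive, because $\bar\eta$ dominates a positive Dirichlet solution in $G$.

Thus $\bar\nu=c|\nabla v||\nabla\sigma|$ is Lipschitz in $t$ and in the tangential variables, and it converges exponentially to a smooth positive function on $\partial G$. In the variable $1-\sigma=ce^{-\lambda t}$, it is therefore Hölder continuous up to $\partial G$.

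(b) For $x\in Z$ and $0<t<T(x)$ we have $\nabla W=\int_t^T\nabla\bar\eta$, and so
$$
\Delta W=\int_t^T\partial_s\bar\eta\,ds+\nabla T\cdot\nabla\bar\eta(T,x)=-\bar\eta+\bar\nu.
$$
In $G$ we have $\Delta W=-\bar\eta$. Since $\nabla W$ is continuous across the front and across $\partial G$, the equation holds in $\mathbb R^d$. Letting $t\to0$ gives the equation for $U$. The other claims follow from the positivity and decay of $\bar\eta$.

(c) By the estimates in (a), $\bar\eta(t,x)=|\nabla\bar\eta(T(x),x)|\,D\,(1+o(1))$ as $D/L\downarrow0$. Integration in $t$ gives (3.2). The bound on $U$ follows because $W$ decreases in time and $D(0,x)\ge cL$ near $\partial E$. ∎

### 3.2. Existence

**Theorem 3.3.** *Under Assumption 1 there is a fast front.*

*Proof.* Lemma A.1 provides a compact set $P\subset E$, contained in finitely many hyperplanes, and a smooth function $\rho:\overline E\setminus P\to(0,1]$ such that
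$$
\{\rho=1\}=\partial E,\qquad\rho\simeq\operatorname{dist}(\cdot,P),\qquad|\nabla\rho|\simeq1,\qquad|D^k\rho|\le C_k\rho^{1-k}.\tag{3.4}
$$
The domains $\Omega_a=P\cup\{\rho<a\}$ are all diffeomorphic to $E$. The liquid at time $t$ will be $\Omega_{R(t)}$. Changing $R$ after a given time does not affect $\bar\eta$ before that time.

*Step 1: Rapid collapse.* Fix a smooth $\phi:[0,1]\to[0,1]$ with $\phi'<0$ on $(0,1)$ and $\phi(\rho)=1-\rho^2$ near $0$. Near $1$, let $\phi=(1-\rho)^2$ for Type (A) and $\phi=1-\rho$ for Type (B). For a large constant $b$, put provisionally $T=\phi(\rho)/b$. This defines $R(t)$ for $t<1/b$.

Let $\Lambda=\min(\rho,1-\rho)$ for Type (A) and $\Lambda=\rho$ for Type (B). By (3.4),
$$
|\nabla T|\simeq\Lambda/b,\qquad|D^kT|\le C\Lambda^{2-k}/b\quad(k=2,3).
$$
Put $V=1/|\nabla T|$ and $S=V^2(T-t)$. For fixed $A$, on the layer $\{0<S<A\}$ we have
$$
\mathcal HS=-V^2(1+O(1/b)),\qquad|\nabla S|^2=V^2(1+O(1/b)).
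$$
Choose $\mu_1>\bar\mu$ and $k_1>1$ with $k_1\mu_1<1$. Let $\Phi(S)=\mu_1(1-e^{-k_1S})$, and fix $A$ with $\Phi(A)>\bar\mu$. For large $b$, in the layer,
$$
\mathcal H\Phi(S)=V^2\Phi'(S)\big(k_1-1+O(1/b)\big)\ge0.
$$

Up to any time before $1/b$, the layer stays away from $P$. We have $\bar\eta\le\Phi(S)$ on $\{S=0\}$ and on $\{S=A\}$. Thus $(\bar\eta-\Phi(S))_+$, extended by zero outside the layer, is bounded and subcaloric.

This function tends to zero in $L^1$ as $t\to0$. For Type (A), $S(0,\cdot)\ge cb>A$, so the layer shrinks to $\partial E$. For Type (B), $\Phi(S(0,\cdot))\ge cbL\ge\mu$ in the layer.

Hence $\bar\eta\le\Phi(S)$ in the layer. Comparing gradients on the front gives
$$
\bar\nu\le\Phi'(0)=k_1\mu_1<1.
$$
We now fix $b$.

*Step 2: Decay of the supercooling.* The set $\Omega_a$ lies in a fixed number of slabs of width $Ca$. So its complement fills half of every ball of radius $C'a$. If the liquid at time $t$ lies in $\Omega_a$, comparison with the free heat flow gives, for each $\theta>0$,
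$$
\sup\bar\eta(t+\theta a^2)\le(1-c_\theta)\sup\bar\eta(t),\tag{3.5}
$$
where $c_\theta>0$ is independent of $a$.

Let $t_a$ be the time at which $R=a$. For small $a$ we have $t_{a/2}-t_a=3a^2/(4b)$. Therefore $m_a:=\sup\bar\eta(t_a)\to0$ as $a\to0$.

*Step 3: Braking.* Put $s=(t-t_a)/a^2$, so that so far $R=a\sqrt{1-bs}$. By (3.5), for any decreasing continuation of $R$,
$$
\sup\bar\eta(t)\le Cm_ae^{-2\lambda_0s},
$$
with $\lambda_0>0$ independent of $a$.

Fix a smooth function $\varrho$ with $\varrho'<0$, equal to $\sqrt{1-bs}$ for $s\le1/(10b)$ and to $\frac12+e^{-\lambda_0s}$ for large $s$. Redefine $R=a\varrho(s)$ for $s\ge0$.

By (3.4), after rescaling by $a$ the fronts are smooth uniformly in $a$. The boundary gradient estimate gives $|\nabla\bar\eta|\le Ca^{-1}m_ae^{-2\lambda_0s}$ for $s\ge1/(10b)$. The speed of the front is at least $ca^{-1}e^{-\lambda_0s}$. Thus $\bar\nu\le Cm_a\le\frac12$ in this range, provided $a$ is small. Fix such an $a$.

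*Step 4: The final rate.* Let $G=\overline{\Omega_{a/2}}$, with first eigenvalue $\lambda$. For large $t$ we have $R=a/2+e^{-\Xi(t)}$, where $\Xi'=\lambda_1:=\lambda_0/a^2$. For a large $t_1$, let $\Xi'$ pass from $\lambda_1$ to $\lambda$ during $[t_1,t_1+1]$, along a fixed smooth positive profile, and let it equal $\lambda$ afterwards.

By (3.3) and Schauder estimates, for $t\ge t_1$,
$$
|\nabla\bar\eta|\le Ce^{-2\lambda_1t_1}e^{-\lambda(t-t_1)},\qquad\text{speed}\ge ce^{-\lambda_1t_1}e^{-\lambda(t-t_1)}.
$$
The constants are independent of $t_1$. So $\bar\nu\le\frac12$ in this range too, if $t_1$ is large. With $\sigma=(1-\rho)/(1-a/2)$ we obtain a fast front. ∎

## 4. Construction of the Target Set

From now on we fix a fast front. We also fix $\nu_*>0$ with $2\nu_*\le\bar\nu\le1-2\nu_*$ on $Z$, and an odd integer $\gamma\ge1+4/\alpha$. The small parameter $\delta$ is a power of $1/4$, and constants do not depend on it. The width of the fingers near $x$ will be comparable to
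$$
\ell(x)=\delta L(x)^\gamma.
$$
Let
$$
\mathcal G=\{g\in\operatorname{Lip}_{\rm loc}(E):\ g=0\text{ on }G,\ \ |g|\le\nu_*,\ \ L|\nabla g|\le1\}.
$$
This set is convex, and it is compact for locally uniform convergence. For $g\in\mathcal G$, the density $\nu=\bar\nu+g$ takes values in $[\nu_*,1-\nu_*]$ on $Z$ and satisfies (3.1), uniformly in $g$.

### 4.1. Fingers

**Proposition 4.1.** *For small $\delta$ and each $g\in\mathcal G$, there is an open set $F=F(g)\subset Z$, with smooth boundary in $E$, such that:*

*(F1) each $x\in\partial F\cap E$ is touched from inside and from outside by balls of radius $c\ell(x)$;*

*(F2) the outer normal $N$ of $F$ satisfies $N\cdot n\ge-C\delta^\alpha$;*

*(F3) for $x\in E$ and $0<r\le L(x)/2$,*
$$
\left|\int_{B_r(x)}(\chi_F-\nu)\right|\le Cr^d\big(\ell(x)/r\big)^\alpha;
$$

*(F4) the map $g\mapsto\chi_{F(g)}$ is continuous into $L^1(E)$.*

*Proof.* *Coordinates.* The gradient flow of $\sigma$ identifies $\overline Z$ with $\partial E\times[0,1]$, with $\partial_\sigma$ a positive multiple of $n$. Triangulate $\partial E$ smoothly. Divide each simplex into the regions where a given barycentric coordinate is the largest. Each such region is diffeomorphic to a cube. It therefore suffices to work in finitely many blocks
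$$
(y,\sigma)\in[0,1]^{d-1}\times(0,1],\qquad\text{where }\sigma\simeq L.
$$

*Standard fingers.* Let $\ell_j=\delta2^{-\gamma j}$ and $N_j=(2^j\ell_j)^{-1/2}$. Then $N_j$ is an integer and $N_j\ge\delta^{-1/2}$. A *cube of generation $j$* is a dyadic cube $\omega=\ell_j(i+[0,1]^{d-1})$, with $i\in\mathbb Z^{d-1}$. Let $c_\omega$ be its center.

Let $\nu_\omega(\sigma)$ be the mollification of $\nu(c_\omega,\cdot)$ at scale $\ell_j$, after extending it by its limit for $\sigma\ge1$. We use it only for $\sigma\simeq2^{-j}$. Let $|y|_m$ denote the $\ell^m$ norm, with $m$ a large even integer. The *standard finger* of $\omega$ is
$$
\{|y-c_\omega|_m<a_\omega(\sigma)\},
$$
where $a_\omega$ is chosen so that the cross-section has volume $\nu_\omega(\sigma)|\omega|$. For $m$ large, depending on $\nu_*$, we have
$$
c\ell_j\le a_\omega\le(\tfrac12-c)\ell_j,\qquad|a_\omega'|+\ell_j|a_\omega''|\le C\delta^\alpha.
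$$

To *cap* this finger at height $\sigma_0$ means to replace it by
$$
a_\omega^{-m}|y-c_\omega|_m^m+\zeta\big((\sigma-\sigma_0)/\ell_j\big)<1.
$$
Here $\zeta$ is a fixed smooth function that vanishes on $(-\infty,0]$, with $\zeta'>0$ on $(0,\infty)$ and $\zeta(1)=1$.

*Transitions.* Divide $[2^{-j-1},2^{-j}]$ into $N_j$ consecutive intervals $I_0,\dots,I_{N_j-1}$ of length $N_j\ell_j/2$. To the cube $\omega$ of generation $j$ and index $i$, assign the interval $I_k$ with $k\equiv i_1\pmod{N_j}$. In the column $\omega\times[2^{-j-1},2^{-j}]$, define $F$ as follows.

- Below $I_k$, it consists of the standard fingers of the cubes of generation $j+1$ inside $\omega$.
- In the first third of $I_k$, all but a fixed one of these fingers are capped.
- In the middle third, the center and radius of the surviving finger are interpolated linearly to $c_\omega$ and $a_\omega$, using a smooth cutoff at the scale of $I_k$.
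- Above that, $F$ is the standard finger of $\omega$.

The layers fit together smoothly. Finally, cap the fingers of generation $0$ at height $1-2\ell_0$.

*Verification.* In units of $\ell_j$, distinct fingers are at distance at least $c$. Each finger is locally a set $\{\Phi<1\}$, where $\Phi$ is bounded in $C^2$. On its boundary,
$$
|\nabla\Phi|\ge c,\qquad\partial_\sigma\Phi\ge-C(\delta^\alpha+N_j^{-1}).
$$
This proves (F1) and (F2). Property (F4) holds because the radii depend continuously on $g$.

For (F3) we may assume $r\ge\ell(x)$. Cut the columns into boxes of height $\ell_j$. Call a box *bad* if it meets the assigned interval of its column, or the region $\sigma>1-2\ell_0$.

On any other box, (3.1) and the smoothness of the Jacobian show that the mean of $\chi_F-\nu$ is $O((\ell/L)^\alpha)$. In a row of boxes in the direction $y_1$, those meeting their assigned interval occupy at most two residue classes modulo $N_j$. Hence the bad boxes in $B_r(x)$, together with the boxes crossing $\partial B_r(x)$, have volume at most $Cr^d(\ell/r+(\ell/L)^{1/2})$. This gives (F3). ∎

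### 4.2. Matching the initial data

We first turn (F3) into an estimate for potentials. Let $\mathcal N_r$ be the fundamental solution of $\Delta$, normalized as $\frac1{2\pi}\log(|x|/r)$ if $d=2$. Let $\ell(x)\le r\le L(x)/10$. Let $\theta$ be either $\chi_{B_r(x)}$ or a cutoff at scale $r$ supported in $B_r(x)$. Then
$$
\big|\mathcal N_r*(\theta(\chi_F-\nu))\big|\le Cr^2\big(\ell(x)/r\big)^{\alpha/2}\qquad\text{on }B_{4r}(x).\tag{4.1}
$$
Indeed, the kernel $\mathcal N_r(x'-\cdot)\theta$ has $L^1$ norm at most $Cr^2$ and total variation at most $Cr$. Replacing $\chi_F-\nu$ by its averages over balls of radius $\sqrt{\ell r}$ therefore costs at most $Cr\sqrt{\ell r}$. By (F3), these averages are $O((\ell/r)^{\alpha/2})$.

**Proposition 4.2.** *For small $\delta$ there are $g\in\mathcal G$ and $\psi\in C^1(\mathbb R^d)$, with $\psi=0$ outside $E$, such that $F=F(g)$ satisfies*
$$
\Delta\psi=\chi_F-\bar\nu\ \text{ in }\mathbb R^d,\qquad|\psi|\le C\delta^{\alpha/2}L^4,\qquad|g|\le C\delta^{\alpha/2}.
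$$

*Proof.* Take a Whitney partition of unity $\{\theta_j\}_{j\ge0}$ on $E$ of the following form. The function $\theta_0\in C_c^\infty(E)$ equals $1$ near $G$. For $j\ge1$, $\theta_j$ is supported in $B_j=B_{r_j}(x_j)$, where $r_j=L(x_j)/20$. The balls $4B_j$ lie in $Z$ and have bounded overlap.

Choose $\zeta_0\in C_c^\infty(E)$ equal to $1$ near $\operatorname{supp}\theta_0$. Choose cutoffs $\zeta_j$ at scale $r_j$, equal to $1$ on $2B_j$ and supported in $3B_j$. For $g\in\mathcal G$, with $r_0=1$, put
$$
\varphi_j=\mathcal N_{r_j}*\big(\theta_j(\chi_{F(g)}-\bar\nu-g)\big),\qquad\psi=\sum_j\zeta_j\varphi_j,
$$
$$
\mathcal R(g)=\sum_j\big(2\nabla\zeta_j\cdot\nabla\varphi_j+\varphi_j\Delta\zeta_j\big).
$$
Then
$$
\Delta\psi=\chi_{F(g)}-\bar\nu-g+\mathcal R(g)\qquad\text{in }E.
$$

By (4.1) and the choice of $\gamma$, we have $|\varphi_j|\le C\delta^{\alpha/2}r_j^4$ on $4B_j$. The same argument gives $|\varphi_0|\le C\delta^{\alpha/2}$ on $E$. Each $\varphi_j$ is harmonic within distance $cr_j$ of $\operatorname{supp}\nabla\zeta_j$. Hence
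$$
|\mathcal R(g)|+L|\nabla\mathcal R(g)|\le C\delta^{\alpha/2},\qquad\mathcal R(g)=0\text{ on }G.
$$
So $\mathcal R$ maps $\mathcal G$ into itself, and it is continuous by (F4). The Schauder–Tychonoff theorem gives a fixed point.

For this fixed point, $\Delta\psi=\chi_F-\bar\nu$ in $E$ and $|\psi|\le C\delta^{\alpha/2}L^4$. Interior estimates give $|\nabla\psi|\le CL$. So the equation also holds across $\partial E$. ∎

### 4.3. The associated obstacle problem

Fix this set $F$, and let $u=U+\psi$. By Lemma 3.2, for small $\delta$ the function $u$ satisfies (1.1), and $u\ge cL^2$ in $E$. Let $w$ be the solution on $(0,\infty)\times\mathbb R^d$ with weight $\chi_F$ and initial value $u$.

**Lemma 4.3.** *The following hold.*

*(a) $u-t\le w\le u$, and $0\le-\partial_tw\le1$. In particular $|\Delta w|\le1$.*

*(b) $w(t,x)>0$ for all $t\ge0$ and $x\in E\setminus F$.*

*(c) $|w-W|\le C\delta^{\alpha/2}L^2$.*

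*Proof.* (a) Where $w>u$ we have $\mathcal H(w-u)=-\mu\le0$. Also $\mathcal H(u-t-w)\le\mu-1\le0$ everywhere. This proves the first inequalities. Lemma 2.1(a), applied to time shifts, then gives $0\le w(t)-w(t+a)\le a$.

(b) The function $w$ is caloric over $E\setminus\overline F$, and $u>0$ there, so it stays positive. Since $\nabla w=0$ at zeros of $w$, Hopf's lemma and (F1) exclude zeros over $\partial F\cap E$.

(c) The function $|w-W-\psi|$ vanishes initially and outside $E$. By Lemma 2.1(b), it lies below every caloric majorant of $|\psi|$. We use two majorants. One is a constant. The other is $C\delta^{\alpha/2}$ times the heat evolution of $|x-x_0|^4$, with $x_0\in\partial E$. They give
$$
|w-W|\le C\delta^{\alpha/2}\min(1,L^4+t^2).
$$
This proves (c) away from $\partial E$. Near $\partial E$ we have $T\le CL$, so it also proves (c) for $t\le T(x)$. For later times, $W(t,x)=0$ and $w(t,x)\le w(T(x),x)$. ∎

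## 5. Properties of the Barrier Set

We now show that the boundary of the barrier set $\{w=0\}$ is smooth over $E$. We begin with the possible blow-up limits.

### 5.1. Entire solutions

In this subsection $v$ is a solution on $\mathbb R\times\mathbb R^d$ with weight $f$, such that
$$
0\le-\partial_tv\le1,\qquad v(0)=0.
$$
Since $|\Delta v|\le1$, Harnack's inequality gives $\sup_{Q_R}v\le CR^2$.

We call $f$ *thick* in a set $H$ if its mean is at least $\nu_*/2$ on all sufficiently large balls contained in $H$. We call $g$ *admissible* if it is continuous and subcaloric, and $0\le g\le v$. By Lemma 2.1(a), the following functions are admissible:

- $v$ itself;
- $v(t,x)-v(t+a,x)$, for $a>0$;
- $g_y=(v(t,x)-v(t,x+y))_+$, whenever $y\cdot\nabla f\le0$.

**Lemma 5.1** (Absorption by the ice). *There are $\theta\in(0,\frac12)$ and $\varepsilon_0\in(0,c_d)$, depending only on $d$ and $\nu_*$, with the following property. Suppose that $f$ is thick in $\{x\cdot e<0\}$, and that $v\le\varepsilon_0R^2$ on $Q_R\cap\{x\cdot e<0\}$ for all large $R$. Then, for admissible $g$ and large $R$,*
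$$
\sup_{Q_R}g\le C\sup_{Q_{2R}\cap\{x\cdot e\ge\theta R\}}g+\frac1{100}\sup_{Q_{4R}}g.\tag{5.1}
$$
*Moreover, $v$ is independent of $t$, and every admissible function that is bounded for $t\le0$ vanishes there. If the hypotheses hold for both $e$ and $-e$, then $v\equiv0$.*

*Proof.* Let $r$ be large, and let $z=(t,x)$ satisfy $B_{2r}(x)\subset\{x\cdot e<0\}$. Test the equation with a spatial cutoff at scale $r$, over the times $[t-4r^2,t-r^2]$. Since $\{v>0\}$ shrinks in time, we obtain
$$
\int_{B_r(x)}f\chi_{\{v(t-r^2,\cdot)>0\}}\le Cr^{d-2}\sup_{Q_{2r}(z)}v.
$$
Suppose that $\sup_{Q_{2r}(z)}v\le c_1r^2$, with $c_1$ small. By thickness, $v(t-r^2,\cdot)$ then vanishes on a fraction at least $\nu_*/4$ of $B_r(x)$. So does $g(t-r^2,\cdot)$. Comparison with a caloric function gives
$$
g(z)\le(1-c_2)\sup_{Q_{2r}(z)}g.
$$

Given $\theta$, choose an integer $m$ with $(1-c_2)^m\le\theta$, and apply this inequality $m$ times with $r=\theta R/(2m)$. This is allowed if $\varepsilon_0$ is small. We get
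$$
g\le\theta\sup_{Q_{4R}}g\qquad\text{on }Q_{2R}\cap\{x\cdot e\le-\theta R\}.\tag{5.2}
$$
Now $\sup_{Q_R}g$ is at most $C$ times the mean of $g$ over $Q_{2R}$. The slab $\{|x\cdot e|<\theta R\}$ fills a fraction at most $C\theta$ of this cylinder. Choosing $\theta$ small gives (5.1).

Suppose that $M=\sup_{t\le0}g<\infty$. Bound $g$ by the heat flow of $g(-R^2,\cdot)$, use (5.2), and let $R\to\infty$. This gives $M\le(1-c)M$, so $M=0$. In particular the time differences of $v$ vanish for $t\le0$, and $v$ is stationary.

If (5.2) holds for both $e$ and $-e$, then the first term on the right of (5.1) can be dropped. Taking $g=v$ and using quadratic growth gives $v\equiv0$. ∎

**Lemma 5.2** (Small solutions). *Suppose that $v\not\equiv0$ and $\sup_{Q_R}v\le\varepsilon_0R^2$ for all large $R$. Suppose also that $f$ is thick in $\{x\cdot e<a\}$ and vanishes elsewhere, where $0\le a\le\infty$. Then:*

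*(a) $a<\infty$, $v$ is stationary, and $v>0$ on $\{x\cdot e>a\}$;*

*(b) $y\cdot\nabla v\ge0$ whenever $y\cdot\nabla f\le0$;*

*(c) if $f=\nu_0\chi_{\{x\cdot e<a\}}$, then for some $a'\in[0,a)$ we have $v=\frac{\nu_0}2(x\cdot e-a')_+^2$ on $\{x\cdot e<a\}$.*

*Proof.* By Lemma 5.1, $v$ is stationary and $a<\infty$. The function $v$ is nonnegative and harmonic in $\{x\cdot e>a\}$. If it vanished there, (5.1) would give $v\equiv0$. So it is positive there.

A positive harmonic function in a half-space grows at most linearly in interior cones. So (5.1) gives
$$
\sup_{B_R}v\le CR+\frac1{100}\sup_{B_{4R}}v.
$$
Iterating, and using quadratic growth, we find $\sup_{B_R}v\le CR$ for large $R$.

Since $v$ is subharmonic, Caccioppoli's inequality bounds the mean of $|\nabla v|^2$ on large balls. By the mean value inequality, $g_y$ is bounded. Lemma 5.1 gives $g_y=0$, which proves (b).

In case (c), part (b) shows that $v$ is a nondecreasing function of $x\cdot e$. Solving the ordinary differential equation with $v(0)=0$ gives the formula. ∎

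**Lemma 5.3** (Flat solutions). *There is $\varepsilon_1=\varepsilon_1(d,\nu_*)>0$ with the following property. Suppose that $f$ is thick in $\mathbb R^d$ and $\partial_ef\le0$. Suppose that, for some $\nu_0\in[\nu_*,1]$,*
$$
|v-\nu_0p_e|\le\varepsilon_1R^2\quad\text{on }Q_R\text{ for all large }R.
$$
*Then $v$ is stationary, $\partial_ev\ge0$, and*
$$
v>0\quad\text{on }\{x\cdot e>|x|/2\}\setminus B_{R_0}\quad\text{for some }R_0.\tag{5.3}
$$

*Proof.* For small $\varepsilon_1$, (5.3) is immediate and Lemma 5.1 applies. Since $|\Delta(v-\nu_0p_e)|\le2$, gradient estimates give $|\nabla(v-\nu_0p_e)|\le C\sqrt{\varepsilon_1}R$ on $B_{3R}$. Hence $\partial_ev>0$ on $B_{3R}\cap\{x\cdot e\ge\theta R\}$.

For $g=g_{ae}$ with $0<a\le1$, the first term on the right of (5.1) therefore vanishes. Since $g$ grows at most quadratically, $g=0$. ∎

**Lemma 5.4** (Monotone solutions). *Let $f=\chi_{F_\infty}$, where $F_\infty$ is open, satisfies an exterior ball condition, and has $0\in\overline{F_\infty}$. Suppose that $\partial_ef\le0$, that $v$ is stationary, that $\partial_ev\ge0$, and that (5.3) holds. Then $0\in F_\infty$. If $0\in\partial\{v>0\}$, then the blow-up of $v$ at $0$ is $p_{e'}$ for some $e'$.*

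*Proof.* Suppose that $0\in\partial F_\infty$, with exterior ball $B$. Then $f=0$ on $B+[0,\infty)e$. On this set $v$ is harmonic, and it is positive by (5.3). Hopf's lemma contradicts $\nabla v(0)=0$.

By monotonicity and (5.3), the set $\{v>0\}$ is connected. On it, $\partial_ev$ is nonnegative and superharmonic, because $\Delta\partial_ev=\partial_ef$. It is not identically zero, by (5.3) and $v(0)=0$. So $\partial_ev>0$ on $\{v>0\}$, and near the origin it is harmonic there.

Suppose that the blow-up at $0$ is a quadratic form $p$. Then $\partial_ep\ge0$, and so $\partial_ep=0$. Let $\mathcal C$ be an open cone whose closure lies in $\{p>0\}\cup\{0\}$. Near the origin, $\overline{\mathcal C}\setminus\{0\}\subset\{v>0\}$. By comparison, $\partial_ev$ dominates there a multiple of the positive homogeneous harmonic function of $\mathcal C$ that vanishes on $\partial\mathcal C$.

If $p$ has rank at least two, then $\{p=0\}$ has zero capacity. We can then choose $\mathcal C$ so that the degree of homogeneity is less than $1$. This contradicts $v\in C^{1,1}$.

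If $p=\frac12(x\cdot e')^2$, we can make the degree less than $1+\alpha_0/2$. On the other hand, $v-p$ is harmonic in $B_{r/2}(re')$ for small $r$. Proposition 2.3 then gives
$$
\partial_ev(re')=\partial_e(v-p)(re')\le Cr^{1+\alpha_0}.
$$
This is again a contradiction. ∎

### 5.2. Absence of singular points

**Theorem 5.5.** *For small $\delta$, every point of $\partial\{w>0\}$ in $(0,\infty)\times E$ is regular.*

*Proof.* By Lemma 4.3(b), all such points lie over $F$. Suppose that there are $\delta_k\to0$ and singular points $z_k=(t_k,x_k)$ of the corresponding solutions $w_k$. We pass to subsequences freely.

Write $L_k=L(x_k)$ and $\ell_k=\delta_kL_k^\gamma$. Let $F_k$ and $\nu_k$ be the corresponding sets and densities. We may assume that
$$
n(x_k)\to n_0,\qquad\nu_k(x_k)\to\nu_0.
$$
By Proposition 4.2, also $\bar\nu(x_k)\to\nu_0$. By Lemma 4.3(a), $t_k\ge u_k(x_k)\ge cL_k^2$. So for a small $c_3>0$ and $r\le c_3L_k$ we can define
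$$
w_{k,r}(t,x)=r^{-2}w_k(t_k+r^2t,\,x_k+rx),\qquad b_k(r)=\sup_{Q_1}w_{k,r}.
$$

*Step 1: Blow-up limits.* Let $r_k/L_k\to0$. By Lemma 4.3(a) and Harnack's inequality, $w_{k,r_k}$ converges locally uniformly to an entire solution $v$ as in Section 5.1. Let
$$
a=\lim\operatorname{dist}(x_k,G)/r_k\in[0,\infty],\qquad H=\{x\cdot n_0<a\}.
$$
By (F1)–(F3) and (3.1), the weight $f$ of $v$ has one of three forms.

- **(i)** If $r_k/\ell_k\to\infty$, then $f=\nu_0\chi_H$.
- **(ii)** If $r_k/\ell_k$ has a finite positive limit, then $f=\chi_{F_\infty}$. Here $F_\infty\subset H$ satisfies a two-sided ball condition, $0\in\overline{F_\infty}$, $f$ is thick in $H$, and $\partial_{n_0}f\le0$.
- **(iii)** If $r_k/\ell_k\to0$, then $f=\chi_{\{x\cdot e<\tilde a\}}$ for some $e$ and some $\tilde a\in[0,\infty]$.

In cases (ii) and (iii), suppose that $0$ is interior to $\{f=1\}$. Then the rescaled weights equal $1$ on a fixed ball around $0$. So (2.1) passes to the limit, and $0\in\partial\{v>0\}$. The blow-up of $v$ at $0$ cannot be of the form $p_{e'}$, since Proposition 2.2(a) would then make $z_k$ regular for large $k$.

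Together with Lemmas 5.2–5.4, this shows:

> $(\ast)$ A limit of type (ii) or (iii) cannot satisfy the hypotheses of Lemma 5.2. A limit of type (ii) cannot satisfy those of Lemma 5.3.

*Step 2: Nondegeneracy at all scales.* Suppose that $b_k(\rho_k)\to0$ for some $\rho_k\le c_3L_k$. By (2.1), $b_k(r)\ge c_d>\varepsilon_0$ for small $r$. Let $r_k$ be the largest $r\le\rho_k$ with $b_k(r)=\varepsilon_0$. Since $\varepsilon_0r_k^2\le b_k(\rho_k)\rho_k^2$, we have $r_k/\rho_k\to0$.

The limit at scale $r_k$ is nonzero, and it satisfies $\sup_{Q_R}v\le\varepsilon_0R^2$ for all $R\ge1$. So Lemma 5.2 applies. By $(\ast)$,
$$
r_k/\ell_k\to\infty,\qquad0<a<\infty,\qquad v=\tfrac{\nu_0}2(x\cdot n_0-a')_+^2\ \text{ on }H,\quad0\le a'<a.\tag{5.4}
$$
In particular $\operatorname{dist}(x_k,G)/\rho_k\to0$. This applies to every subsequence. Hence there is $c_0>0$ such that, for large $k$,
$$
b_k(r)\ge c_0\qquad\text{for all }r\le d_k:=\min\big(c_3L_k,\operatorname{dist}(x_k,G)\big).\tag{5.5}
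$$

*Step 3: Flatness at one scale.* We claim that there are $\rho_k\le d_k$ such that
$$
\rho_k/\ell_k\to\infty,\qquad\rho_k/L_k\to0,\qquad\sup_{Q_1}|w_{k,\rho_k}-\nu_0p_{n_0}|\to0.\tag{5.6}
$$

Suppose first that $x_k$ stays away from $G$. By Lemma 4.3(c), $W(z_k)/L_k^2\to0$. By (3.2) and monotonicity in time, the limit of $D(z_k)/L_k$ lies in $[-\infty,0]$.

If this limit were negative, then $W$ would vanish on $Q_{cL_k}(z_k)$ for a small $c$; here we use $|\nabla T|\ge cL$. Lemma 4.3(c) would then contradict (5.5). So the limit is zero. Now (3.2) and Lemma 4.3(c) give (5.6), provided $\rho_k/L_k\to0$ slowly enough.

Suppose next that $\operatorname{dist}(x_k,G)\to0$. Since $W>0$ over $G$, we must have $t_k\to\infty$. Hence $b_k(c_3L_k)\to0$, and Step 2 gives scales $r_k$ satisfying (5.4). By (5.5), $a'=0$. So (5.6) holds with $\rho_k=ar_k/2$.

*Step 4: Flatness down to the scale of the fingers.* As in the stability theory of [1], we compare with solutions of constant weight. In this step constants may depend on $c_0$. Write $\hat\nu=\nu_k(x_k)$, and let $\|\cdot\|$ be the supremum norm on $Q_1$. Put
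$$
\kappa(r)=(\ell_k/r)^{\alpha/2}+(r/L_k)^{\alpha/2}.
$$
Let $A\ell_k\le r\le\rho_k$, with $A$ and $k$ large, so that $\kappa=\kappa(r)$ is small. Suppose that $\varphi=\|w_{k,r}-\hat\nu p_e\|$ is small.

Let $v$ be the solution with weight $\hat\nu$ in $Q_1$ that has the same parabolic boundary values as $w_{k,r}$. By (4.1) and (3.1), the two weights differ in $B_1$ by the Laplacian of a function of size $C\kappa$. Lemma 2.1(b) gives
$$
\|v-w_{k,r}\|\le C\kappa.
$$

Apply Proposition 2.2(b) to $v/\hat\nu$. It gives $e'$ and a small number $a$. If $a<0$, evaluate the expansion at the origin, where $w_{k,r}=0$. If $a>0$, evaluate it on $Q_{a/2}$ and use (5.5). In both cases $ca^2\le C\kappa+C|a|^3$, and so $|a|\le C\sqrt\kappa$. Consequently
$$
\|w_{k,\beta r}-\hat\nu p_{e'}\|\le C\Big(\beta+\frac{|a|}\beta+\frac\kappa{\beta^2}\Big)\le C\beta\qquad\text{for }\kappa^{1/4}\le\beta\le1.\tag{5.7}
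$$
We also have $\|w_{k,\beta r}-\hat\nu p_e\|\le\varphi\beta^{-2}$. Put $\omega=\varphi^{1/3}+\kappa^{1/4}$, and compare the two bounds at $\beta=\omega$. This gives
$$
|e-e'|\le C\omega,\qquad\|w_{k,\beta r}-\hat\nu p_e\|\le C\omega\quad\text{for }\kappa^{1/4}\le\beta\le1.\tag{5.8}
$$

We now iterate. Start with $s_0=\rho_k$ and $e_0=n_0$, and put $s_{j+1}=\kappa(s_j)^{1/4}s_j$ as long as $s_j\ge A\ell_k$. By (5.7), the flatness at the next scale satisfies $\varphi_{j+1}\le C\kappa(s_j)^{1/4}$. So it remains small. Since $s_{j+1}\le s_j/2$,
$$
\sum_j\omega_j\le\varphi_0^{1/3}+C\sum_j\kappa(s_j)^{1/12}\le\varphi_0^{1/3}+CA^{-\alpha/24}+C(\rho_k/L_k)^{\alpha/24}.
$$
By (5.6) and (5.8), we can fix $A$ so that, for all large $k$,
$$
\|w_{k,r}-\nu_0p_{n_0}\|\le\varepsilon_1\qquad\text{for }A\ell_k\le r\le\rho_k.\tag{5.9}
$$

*Step 5: Conclusion.* Blow up at the scale $r_k=\ell_k$. The limit is of type (ii). Since $d_k/\ell_k\to\infty$, we have $H=\mathbb R^d$. By (5.9), the limit satisfies the hypotheses of Lemma 5.3. This contradicts $(\ast)$. ∎

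## 6. Connection to the Stefan Problem

**Theorem 6.1.** *For small $\delta$, the function $\eta=-\partial_tw$ is a global classical solution with data $(\mu,E)$, and $\{\tau<\infty\}=F$. As $\delta\to0$, we have $\eta\rightharpoonup\bar\eta$ and $\chi_F\rightharpoonup\bar\nu$.*

*Proof.* For $x\in E$ let $\tau(x)=\sup\{t:w(t,x)>0\}$. This function is lower semicontinuous, and $\tau\ge u>0$. It is infinite on $E\setminus F$ by Lemma 4.3(b). Since $w$ is subcaloric and vanishes outside $E$, it tends to zero uniformly. So $\tau$ is finite on $F$, by (2.1).

On $\{w>0\}$, the function $\eta=\chi_F-\Delta w$ is caloric, with values in $[0,1]$. Each compact subset of $E$ lies in the liquid for a short time. There the distributional initial trace of $\eta$ is $\chi_F-\Delta u=\mu$. Hence $\eta(t)\to\mu$ in $L^1$.

Every liquid point is joined within the liquid to the initial time by a vertical segment. Since $E$ is connected and $\mu\not\equiv0$, the strong maximum principle gives $\eta>0$ on $\{w>0\}$.

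By Theorem 5.5, the free boundary over $E$ is smooth, and $\eta$ is smooth up to it and vanishes on it. Let $N$ be its spatial normal pointing into the liquid, and let $V$ be its speed in that direction. On the free boundary, $\nabla w=0$ and $D^2w=N\otimes N$. Differentiating $\nabla w=0$ along the motion gives $\nabla\eta=VN$. By Hopf's lemma, $V=|\nabla\eta|>0$.

Thus $\tau$ is smooth on $F$, with $|\nabla\tau|=1/V$. Lower semicontinuity gives continuity at the points where $\tau=\infty$. The time difference quotients of $-w$ are subcaloric, bounded by $1$, and zero outside $E$. So $\eta$ lies below the Dirichlet heat flow of $1$ in $E$, and it is continuous across $\partial E$.

By Lemma 4.3(b), the equation for $w$ can be written as
$$
h=\eta-\chi_{\{\eta>0\}}=-\Delta w-\chi_{E\setminus F}\qquad\text{in }(0,\infty)\times\mathbb R^d.
$$
Differentiating in time gives $(St_1)$. Also $h(t)\to\mu-\chi_E$, because $\tau>0$ on $E$. The two weak limits follow from Lemma 4.3(c) and Proposition 4.2. ∎

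*Proof of Theorems 1.2 and 1.3.* Theorem 1.3 is contained in Theorem 6.1. By Theorem 3.3, a fast front exists. The functions $\chi_F$ converge weakly to $\bar\nu$, which is not a characteristic function. So infinitely many of the solutions are distinct. Property (a) is part of Definition 1.1.

For (b), a component of the ice that does not meet $\mathbb R^d\setminus E$ is a compact subset of $E$. Take a point of it where $\tau$ is smallest. A short segment from this point in the direction $-\nabla\tau$ lies in the same component and carries smaller values of $\tau$. This is a contradiction. ∎

Finally, we show that in general the interface cannot be separated from $\partial E$. The argument is the classical one for ill-posedness; compare [10].

**Proposition 6.2.** *Let $\eta\ge0$ be bounded, vanish outside $E$, and satisfy part 1 of Definition 1.1. Suppose that $\mu|_E$ extends analytically near $x_0\in\partial E$. If $\eta$ vanishes near $(t_0,x_0)$ for some $t_0>0$, then $\partial E$ is analytic near $x_0$.*

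*Proof.* Let $v=\int_0^{t_0}\eta\,dt$. Near $x_0$ we have
$$
\Delta v=h(t_0)-h(0)=(1-\mu)\chi_E,
$$
and $v=0$ outside $E$. Thus $v=|\nabla v|=0$ on $\partial E$, and by Schauder estimates $v$ is smooth up to $\partial E$. Since $1-\mu$ is analytic and positive, the theorem of Kinderlehrer and Nirenberg [15] shows that $\partial E$ is analytic there. ∎

## Appendix A. A Spine for the Domain

That a compact manifold with boundary collapses to a lower-dimensional spine is classical. We need a version with scale-invariant bounds.

**Lemma A.1.** *There are a compact set $P\subset E$, contained in finitely many hyperplanes, and a smooth function $\rho:\overline E\setminus P\to(0,1]$ satisfying (3.4).*

*Proof.* *The set $P$.* Let $\phi$ be the signed distance to $\partial E$, positive in $E$. Let $\tilde\phi$ be its piecewise linear interpolant on a fine regular triangulation of $\mathbb R^d$. On a fixed collar of $\partial E$ we then have $\nabla\phi\cdot\nabla\tilde\phi\ge\frac12$.

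Choose a level $a>0$ inside this collar that is not a vertex value, and let $K=\{\tilde\phi\ge a\}$. Then $\partial K$ is a Lipschitz graph over $\partial E$ in normal coordinates. The triangulation divides $K$ into convex polytopes $C_i$.

Form a graph whose vertices are the $C_i$ and one root, representing $E\setminus K$. Its edges are the common facets. Choose a spanning tree. On each facet belonging to the tree, choose a relatively interior point $m$. Take $r_0$ so small that the balls $B_{10r_0}(m)$ are disjoint, lie in $E$, and meet no other facet. Put
$$
P=\bigcup_i\partial C_i\setminus\bigcup_mB_{r_0}(m).
$$

*A Lipschitz function.* Let $\rho_+=\operatorname{dist}(\cdot,\partial C_i)$ on $C_i$, and $\rho_+=a-\tilde\phi$ outside $K$. Define
$$
\rho_0=\rho_++\sum_m(r_0-|x-m|)_+.
$$
Then $\rho_0$ is Lipschitz and comparable to $\operatorname{dist}(\cdot,P)$. We claim that, for each $x\notin P$ with $\rho_0(x)$ small, there is a unit vector $v$ such that
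$$
\partial_v\rho_0\ge c\qquad\text{a.e. in }B_{c\rho_0(x)}(x).\tag{A.1}
$$

Suppose that $x$ lies outside the balls $B_{2r_0}(m)$. If $x\in C_i$, let $v$ point towards a fixed interior point of $C_i$, and use the concavity of $\rho_+$. If $x\notin K$, take $v=-\nabla\phi(x)$.

In $B_{3r_0}(m)$, choose coordinates with $m=0$ and with the facet in $\{x_d=0\}$. If $r_0$ is small, then on the two sides of the facet
$$
\rho_0=a_\pm|x_d|+(r_0-|x|)_+,\qquad a_\pm>0.
$$
If the first term is the larger, take $v=\operatorname{sign}(x_d)e_d$. Otherwise take $v=-(x',0)/|x'|$. This proves (A.1).

*Smoothing.* Take a Whitney partition of unity $\{\theta_j\}$ of $\mathbb R^d\setminus P$, with scales $r_j$. Let
$$
\rho_1=\sum_j\theta_j\,(\rho_0*\varphi_{\kappa r_j}),
$$
where $\varphi_r$ is a mollifier at scale $r$ and $\kappa$ is small. In $\nabla\rho_1$, the terms containing $\nabla\theta_j$ sum to $O(\kappa)$. Hence (A.1) shows that, near $P$, the function $\rho_1$ satisfies the last three conditions in (3.4).

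Gluing the vectors $v$ by a partition of unity gives a smooth vector field along which both $\rho_0$ and $\rho_1$ increase. So for small $\varepsilon$, the manifold $M=\overline E\cap\{\rho_1\ge\varepsilon\}$ is the set $\overline E\cap\{\rho_0\ge\varepsilon\}$ with its corners rounded.

*Extension.* The latter set consists of a collar of $\partial E$, a convex body inside each $C_i$, and a short tube through each $B_{r_0}(m)$. Thus $M$ is a collar with one $0$-handle for each $C_i$ and one $1$-handle for each edge of the tree.

Starting from the leaves, these handles cancel in pairs [18, Theorem 5.4]. So $M$ is diffeomorphic to $\partial E\times[0,1]$. We can therefore extend $\rho_1$ from $\{\rho_1\le\varepsilon\}$ across $M$, without critical points and with the value $1$ on $\partial E$. This extension is $\rho$. ∎
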